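\documentclass[11pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\om}{\Omega}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{\textbf{Existence and nonexistence of entire solutions of the Born--Infeld equation with prescribed charges}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in dimensions $n\ge3$ the electrostatic Born--Infeld equation with finitely many point charges has no weak solution vanishing at infinity if two of the charges are large and of opposite signs. This disproves a published existence statement in $\R^3$. The solvable charge vectors form a closed set homeomorphic to an explicit polyhedron. For every other charge vector, part of the flux concentrates on segments joining the charges. We also show that a light segment cannot end in a region where the charge density is in $L^{n-1}$, the exponent being optimal, and that every density in $L^1\cap L^2$ admits a weak solution.
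\end{abstract}

\section{Introduction}

In 1934, Born and Infeld \cite{BI} proposed an electrodynamics in which a point charge has finite energy. The potential of a static charge distribution $\rho$ should satisfy
\begin{equation}\label{eq:bi}
-\dv\Big(\frac{\nabla u}{\sqrt{1-|\nabla u|^2}}\Big)=\rho\quad\mbox{in }\R^n,\qquad \lim_{|x|\to\infty}u(x)=0 .
\end{equation}
The same equation prescribes the mean curvature of a spacelike graph in Minkowski space. Bartnik--Simon \cite{BS} solved the Dirichlet problem for bounded $\rho$. Isolated singularities were studied by Ecker \cite{E} and Klyachin--Miklyukov \cite{KM}.

Let $n\ge3$ and let $\rho$ be a finite signed measure. Write
\[
F(p)=1-\sqrt{1-|p|^2},\qquad \D u=\nabla F(\nabla u)=\frac{\nabla u}{\sqrt{1-|\nabla u|^2}} .
\]
A \emph{weak solution} of \eqref{eq:bi} is a Lipschitz function $u$, tending to $0$ at infinity, such that $|\nabla u|<1$ a.e., $\D u\in L^1_{loc}(\R^n)$, and $-\dv\D u=\rho$ as distributions. The only candidate is the unique minimizer $u_\rho$ of
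\[
I_\rho(u)=E(u)-\int u\,\ud\rho,\qquad E(u)=\int_{\R^n}F(\nabla u)\,\ud x,
\]
in the class $X$ of $1$-Lipschitz functions with $\nabla u\in L^2$ that tend to $0$ at infinity. Since $\nabla F$ blows up at $|p|=1$, it is not clear that $u_\rho$ solves \eqref{eq:bi}. In particular it may have a \emph{light segment}, that is, a segment $[x,y]$ with $u(x)-u(y)=|x-y|>0$. We call $x$ its upper end and $y$ its lower end.

The original case is that of point charges,
\begin{equation}\label{eq:pt}
\rho=\sum_{i=1}^k b_i\delta_{P_i},\qquad b=(b_1,\dots,b_k)\in\R^k,
\end{equation}
where $k\ge2$ and the points $P_i$ are distinct.

\begin{thm}[Bonheure--d'Avenia--Pomponio \cite{BdP}]
Let $\rho$ be given by \eqref{eq:pt}.
\begin{itemize}
\item[-] Outside the segments $[P_i,P_j]$, the minimizer $u_\rho$ is a classical solution with $|\nabla u_\rho|<1$.
\item[-] The same is true in $\R^n\setminus\{P_1,\dots,P_k\}$ if the charges are sufficiently small, or the points sufficiently far apart.
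\end{itemize}
\end{thm}

Explicit smallness conditions were given by Bonheure--Colasuonno--F\"oldes \cite{BCF}. These works leave open the case of large charges of opposite signs. For $n=3$, Kiessling \cite{K} stated that a weak solution, real analytic away from the $P_i$, exists for all positions and all charges. A gap in the argument was noted in \cite{BdP}, and a correction was published in \cite{K2}. Byeon--Ikoma--Malchiodi--Mari \cite{BIMM} asked for a proof based directly on $I_\rho$. They proved that point charges in bounded planar domains always give weak solutions without light segments. They also observed that adding a dipole at the ends of a light segment does not change the minimizer, and so obtained unsolvable data consisting of a dipole together with a specially constructed density.

Our main theorem shows that point charges alone already give unsolvable data, so that the statement of \cite{K,K2} is false. For a unit vector $e$, set
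\[
c_n=\frac{2^{n+1}}{\sqrt3}\int_{S^{n-1}}\frac{\ud\omega}{|\omega-e|}.
\]
This is finite exactly when $n\ge3$, and $c_3=64\pi/\sqrt3<117$.

\begin{thm}\label{thm:main}
Let $n\ge3$, let $\rho$ be given by \eqref{eq:pt}, and let $d=\max_{i,j}|P_i-P_j|$. If
\[
\max_i b_i>c_n(k-1)d^{n-1}\quad\mbox{and}\quad \min_i b_i<-c_n(k-1)d^{n-1},
\]
then \eqref{eq:bi} has no weak solution.
\end{thm}

Thus any configuration containing both signs becomes unsolvable when it is shrunk enough. We can also describe all solutions with singularities at the given points. Let
\[
H=\{h\in\R^k:\ |h_i-h_j|\le|P_i-P_j|\ \mbox{ for all }i,j\}.
\]
Call $(i,j)$ a \emph{light pair} of $h\in H$ if $i\ne j$ and $h_i-h_j=|P_i-P_j|$. Let $u_h$ be the minimizer of $E$ among the $u\in X$ with $u(P_i)=h_i$ for all $i$. Put $\tau_{ij}=(P_i-P_j)/|P_i-P_j|$, and let $\mathbf e_1,\dots,\mathbf e_k$ be the standard basis of $\R^k$.

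\begin{thm}\label{thm:space}
Let $n\ge3$.
\begin{itemize}
\item[(i)] For each $h\in H$, $u_h$ is a weak solution of \eqref{eq:bi}, \eqref{eq:pt} for a unique charge vector $b=a(h)$. Every weak solution of \eqref{eq:bi}, \eqref{eq:pt} arises in this way.
\item[(ii)] The map $a$ is a homeomorphism of $H$ onto a closed set $\mathcal S\subset\R^k$, and $a(\Int H)=\Int\mathcal S$. If $h\in\Int H$, then $u_h$ is real analytic with $|\nabla u_h|<1$ away from the $P_i$. If $h\in\partial H$, then $u_h$ has a light segment.
\item[(iii)] Let $b\in\R^k$ and let $\rho$ be given by \eqref{eq:pt}. Then $u_\rho=u_h$ if and only if
\begin{equation}\label{eq:dec}
b=a(h)+\sum\sigma_{ij}(\mathbf e_i-\mathbf e_j)\quad\mbox{for some }\sigma_{ij}\ge0,
\end{equation}
the sum being over the light pairs of $h$. In that case
\begin{equation}\label{eq:string}
-\dv\Big(\D u_\rho+\sum\sigma_{ij}\,\tau_{ij}\,\mathcal H^1|_{[P_i,P_j]}\Big)=\rho .
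\end{equation}
\end{itemize}
\end{thm}

\begin{cor}\label{cor:dip}
Let $n\ge 3$. There is $\gamma_n\in(0,c_n]$ with the following property. Let $\rho=q(\delta_{P_1}-\delta_{P_2})$ with $q>0$, and let $q_*=\gamma_n|P_1-P_2|^{n-1}$. For $q<q_*$, \eqref{eq:bi} has a weak solution, analytic away from the charges. For $q=q_*$, it has a weak solution with the light segment $[P_1,P_2]$. For $q>q_*$, it has no weak solution, and $u_\rho$ does not depend on $q$.
\end{cor}

The method is taken from work on a different equation. Bao--Xiong--Zhou \cite{BXZ} constructed entire solutions of the planar Monge--Amp\`ere equation without an ordered pair of sub- and supersolutions. They attach one barrier, with a conical vertex, to the solution at a single point, and they get their estimate by comparing the total masses of the two functions. We do the same with fluxes in place of Monge--Amp\`ere measures. The barrier here is a convex cone that contains light rays towards all the other charges and nevertheless has locally finite flux. In the plane this flux diverges logarithmically. Theorem \ref{thm:space} is the counterpart of the descriptions of Monge--Amp\`ere solutions with $k$ singular points in \cite{GMM,JX,BXZ}, where all nonnegative masses occur. Singular segments between point masses also appear for that equation when $n\ge 3$; see Mooney \cite{M}.

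The comparison of masses applies to densities as well. Let $\om\subset\R^n$ be open and let $\rho$ be a signed Radon measure on $\om$. A locally Lipschitz $u$ with $|\nabla u|\le1$ is a \emph{local minimizer} if
\begin{equation}\label{eq:loc}
\int\varphi\,\ud\rho\le\int\big(F(\nabla u+\nabla\varphi)-F(\nabla u)\big)\,\ud x
\end{equation}
for all Lipschitz $\varphi$ with compact support in $\om$ and $|\nabla u+\nabla\varphi|\le1$. For bounded $\rho$, light segments extend to the boundary \cite{BS}. For $\rho\in L^1\cap L^q(\R^n)$ with $q>n$, Haarala \cite{H} and Bonheure--Iacopetti \cite{BIa} proved that $u_\rho$ is a weak solution with $\sup|\nabla u_\rho|<1$. Light segments with $\rho\in L^q$, $q<n-1$, were constructed in \cite{BIMM}, where it was asked whether they can occur for $q\ge n-1$. They cannot.

\begin{thm}\label{thm:light}
Let $n\ge2$ and let $u$ be a local minimizer in $\om$. If $\rho^-\in L^{n-1}_{loc}(\om)$, then every light segment in $\om$ can be prolonged, as a light segment, past its lower end. If $\rho^+\in L^{n-1}_{loc}(\om)$, the same holds at the upper end. In particular, for $n\ge3$, $u_\rho$ has no light segment if either $\rho^+$ or $\rho^-$ belongs to $L^{n-1}_{loc}(\R^n)$.
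\end{thm}

\begin{rem}
The exponent is optimal for $n\ge3$. Let $u(x)=(3|x|+x\cdot e)/4$ and $\omega=x/|x|$. Then
\[
\D u=\frac{3\omega+e}{\sqrt3\,|\omega-e|},\qquad
\dv\D u=\frac{6(n-1)+1+\omega\cdot e}{2\sqrt3\,|x|\,|\omega-e|}.
\]
The second formula holds in distributions, because the component of $\D u$ orthogonal to $e$ is bounded. By convexity of $F$, $u$ is a local minimizer for $\rho=-\dv\D u$, and $\rho\in L^q_{loc}$ for all $q<n-1$. Its light ray $\{te:t\ge0\}$ ends at the origin.
\end{rem}

Finally, weak solvability was obtained in \cite{BIMM} for locally square integrable densities, provided that there is no light segment. In the whole space this proviso can be removed in every dimension.

\begin{thm}\label{thm:L2}
If $n\ge3$ and $\rho\in L^1\cap L^2(\R^n)$, then $u_\rho$ is a weak solution of \eqref{eq:bi} and $\D u_\rho\in L^2(\R^n)$.
\end{thm}

We do not decide whether $u_\rho$ is a weak solution for all $\rho\in L^1\cap L^q$ when $1\le q<2$.

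Section 2 contains the proofs of Theorems \ref{thm:main} and \ref{thm:space} and of Corollary \ref{cor:dip}. Theorems \ref{thm:light} and \ref{thm:L2} are proved in Sections 3 and 4.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:space}}

We begin with four preliminary facts.

\medskip
\noindent\emph{Minimizers.} If $\varphi\in X-X$, then $|\varphi|\ge\|\varphi\|_\infty/2$ on a ball of radius $\|\varphi\|_\infty/4$. The Sobolev inequality therefore gives
\begin{equation}\label{eq:sob}
\|\varphi\|_\infty^n\le C\|\nabla\varphi\|_2^2 .
\end{equation}
We have $|p|^2/2\le F(p)\le|p|^2$, and $F(p)-|p|^2/2$ is convex. A sequence in $X$ with bounded energy thus has a subsequence that converges boundedly and locally uniformly to an element of $X$, and $E$ is lower semicontinuous along it. Hence $u_\rho$ exists, and
\[
I_\rho(v)\ge I_\rho(u_\rho)+\tfrac12\|\nabla(v-u_\rho)\|_2^2\qquad\mbox{for }v\in X.
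\]
Adding two such inequalities and using \eqref{eq:sob}, we get
\begin{equation}\label{eq:stab}
\|u_\rho-u_{\rho'}\|_\infty^n\le C\|\nabla(u_\rho-u_{\rho'})\|_2^2\le C\big(|\rho-\rho'|(\R^n)\big)^{\frac n{n-1}} .
\end{equation}

\noindent\emph{Weak solutions are minimizers.} Let $u$ be a weak solution. By mollification,
\begin{equation}\label{eq:weak}
\int\D u\cdot\nabla\varphi\,\ud x=\int\varphi\,\ud\rho
\end{equation}
for all compactly supported Lipschitz $\varphi$. Taking $\varphi=(u-\varepsilon)_+-(-u-\varepsilon)_+$ and letting $\varepsilon\to0$, we find $\D u\cdot\nabla u\in L^1$. So $u\in X$ and $\D u\in L^1+L^2$. The same truncation, applied to $\varphi$, extends \eqref{eq:weak} to all $\varphi\in X-X$. By convexity, $E(v)-E(u)\ge\int(v-u)\,\ud\rho$ for $v\in X$. Thus $u=u_\rho$.

\medskip
\noindent\emph{Comparison of masses.} Let $u$ be a local minimizer in $\om$, and let $v$ be locally Lipschitz with $|\nabla v|<1$ a.e. For $t\in\R$ and $\eta>0$, put
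\begin{equation}\label{eq:phi}
\varphi=\min\{1,(v-u-t)_+/\eta\}.
\end{equation}
If $\varphi$ has compact support in $\om$ and $\D v$ is integrable on that support, then
\begin{equation}\label{eq:mass}
\int\varphi\,\ud\rho\le\int\D v\cdot\nabla\varphi\,\ud x .
\end{equation}
Indeed, the gradient of $u+\eta\varphi$ is $\nabla v$ on $G=\{0<v-u-t<\eta\}$ and $\nabla u$ a.e.\ elsewhere. By \eqref{eq:loc} and convexity,
\[
\eta\int\varphi\,\ud\rho\le\int_G\big(F(\nabla v)-F(\nabla u)\big)\le\int_G\D v\cdot(\nabla v-\nabla u)=\eta\int\D v\cdot\nabla\varphi .
\]

\noindent\emph{Regularity.} We use the following case of \cite[Theorems 3.2 and 4.1]{BS}. Suppose that $u$ minimizes $\int_BF(\nabla u)$ among the $1$-Lipschitz functions on a closed ball $\bar B$ with the same boundary values. Then every light segment in $B$ extends to a light segment with both ends on $\partial B$. If there is no light segment in $\bar B$, then $u$ is smooth in $B$, with $|\nabla u|<1$ and $\dv\D u=0$. It is then real analytic by elliptic regularity.

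\begin{proof}[Proof of Theorem \ref{thm:space}]
For $h\in H$, take a $1$-Lipschitz extension of the values $h_i$ and truncate it between $\pm(R-|x|)_+$, with $R$ large. This gives an admissible function, so $u_h$ exists and is unique. Truncation also shows that
\[
m(h):=\min\{0,h_1,\dots,h_k\}\le u_h\le\max\{0,h_1,\dots,h_k\}=:M(h).
\]
Put $V(h)=E(u_h)$ on $H$ and $V=+\infty$ elsewhere. Then $V$ is convex and lower semicontinuous. For $\rho$ as in \eqref{eq:pt},
\begin{equation}\label{eq:sub}
u_\rho=u_h\quad\Longleftrightarrow\quad b\in\partial V(h).
\end{equation}

\medskip
\noindent\textbf{Step 1.} We claim that if $h\in\Int H$ and $b\in\partial V(h)$, then for each $i$,
\begin{equation}\label{eq:bound}
-c_n(k-1)\big(M(h)-h_i\big)^{n-1}\le b_i\le c_n(k-1)\big(h_i-m(h)\big)^{n-1}.
\end{equation}

Replacing $(h,b)$ by $(-h,-b)$, we see that it suffices to prove the upper bound. Assume $P_i=0$, and let
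\[
N(x)=\frac34|x|+\frac14\max_{j\ne i}\,\tau_{ji}\cdot x .
\]
This function is convex and homogeneous of degree one. It satisfies $|x|/2\le N(x)\le|x|$, and $N(P_j)=|P_j|$ for all $j$. For a.e.\ $x$, with $\omega=x/|x|$ and $j$ a maximizing index,
\[
\nabla N=\tfrac34\omega+\tfrac14\tau_{ji},\qquad 1-|\nabla N|^2=\tfrac3{16}|\omega-\tau_{ji}|^2 .
\]
Therefore $\D N$ is homogeneous of degree zero, and
\begin{equation}\label{eq:flux}
\int_{S^{n-1}}|\D N|\,\ud\omega\le\frac4{\sqrt3}\sum_{j\ne i}\int_{S^{n-1}}\frac{\ud\omega}{|\omega-\tau_{ji}|}=2^{1-n}c_n(k-1).
\end{equation}

Moreover $\dv\D N\ge0$ in distributions. To see this, let $N'$ be a mollification of $\lambda N$, where $0<\lambda<1$. Then $\dv\D N'=\operatorname{tr}\big(\nabla^2F(\nabla N')\nabla^2N'\big)\ge0$. Remove the mollification and then let $\lambda\to1$, using $|\D(\lambda N)|\le|\D N|\in L^1_{loc}$.

Let $v=h_i-N$. Then $v(0)=u_h(0)$. Since $h\in\Int H$, we have $v(P_j)=h_i-|P_j|<h_j$ for $j\neq i$. Define $\varphi$ by \eqref{eq:phi} with $u=u_h$, $t=-\eta$ and $\eta$ small. Then $\varphi(P_i)=1$ and $\varphi(P_j)=0$ for $j\ne i$. Also $\varphi$ vanishes outside $B_R$, where $R=2(h_i-m(h)+\eta)$.

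Let $\chi=\min\{1,(R+\varepsilon-|x|)_+/\varepsilon\}$, so that $\chi\ge\varphi$. By \eqref{eq:mass} and $\dv\D N\ge0$,
\[
b_i\le-\int\D N\cdot\nabla\varphi\le-\int\D N\cdot\nabla\chi\le(R+\varepsilon)^{n-1}\int_{S^{n-1}}|\D N|\,\ud\omega .
\]
Letting $\varepsilon,\eta\to0$ and using \eqref{eq:flux}, we obtain \eqref{eq:bound}.

\medskip
\noindent\textbf{Step 2.} For every $h\in H$, we show that $|\nabla u_h|<1$ a.e.\ and $\D u_h\in L^1_{loc}$.

Let $0<1-t<s<1$. Then $sh\in\Int H$. By \eqref{eq:bound}, the subgradients of $V$ at $sh$ are bounded independently of $s$. Hence $V(sh)-V((1-t)h)\le Ct$. Letting $s\to1$ and using lower semicontinuity, we get
\[
E(u_h)-E((1-t)u_h)\le V(h)-V((1-t)h)\le Ct .
\]
Divide by $t$ and let $t\to0$. Fatou's lemma gives
\[
\int_{\R^n}\frac{|\nabla u_h|^2}{\sqrt{1-|\nabla u_h|^2}}\,\ud x\le C,
\]
which proves the claim.

\medskip
\noindent\textbf{Step 3.} We show that $\dv\D u_h$ is a combination of the $\delta_{P_i}$. Compare \cite{BdP} for the equation away from the charges.

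Write $u=u_h$, $D=\D u$ and $w=\sqrt{1-|\nabla u|^2}$. Note that $1/w\le1+|D|\in L^1_{loc}$. Let $\Sigma$ be the union of the segments $[P_i,P_j]$ over the light pairs of $h$. By the result of \cite{BS} quoted above, a light segment can be prolonged past any end that is not one of the $P_i$. As $u$ is bounded, every light segment lies in $\Sigma$. So outside $\Sigma\cup\{P_1,\dots,P_k\}$, $u$ is real analytic, $|\nabla u|<1$ and $\dv D=0$.

Consider a point of $\Sigma$ other than the $P_i$. It is interior to a light segment. Choose coordinates $x=(x',x_n)$ centered at this point, and subtract a constant from $u$, so that $u(0,x_n)=x_n$ for $|x_n|\le2\ell$. The Lipschitz bounds from the two points $(0,\pm2\ell)$ give
\begin{equation}\label{eq:quad}
|u(x)-x_n|\le|x'|^2/(2\ell)\qquad\mbox{for }|x_n|\le\ell .
\end{equation}
Thus $\nabla u(0)=e_n$, and every light segment through $0$ lies on the $x_n$-axis. Take a small ball $B$ about $0$ that contains no $P_i$ and meets $\Sigma$ only in this axis.

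Let $\chi_r(x')$ be a cutoff equal to $1$ for $|x'|\le r$ and to $0$ for $|x'|\ge2r$, with $|\nabla\chi_r|\le C/r$. Put
\[
m_r=\int_{B\cap\{|x'|<2r\}}\frac{\ud x}{w},
\]
so that $m_r\to0$ as $r\to0$. If $\psi$ is Lipschitz, has compact support in $B$ and vanishes on the axis, then $\nabla(\chi_r\psi)$ is bounded uniformly in $r$. Hence
\begin{equation}\label{eq:axis}
\int D\cdot\nabla\psi=\lim_{r\to0}\int D\cdot\nabla(\chi_r\psi)=0 .
\end{equation}

Fix $\zeta\in C_c^\infty(B)$. Set $\xi=\chi_r\zeta$ and $J_r=\int\xi^2|\nabla u-e_n|^2/w$. Apply \eqref{eq:axis} to $\psi=\xi^2(u-x_n)$. Since
\[
2D\cdot(\nabla u-e_n)=\frac{|\nabla u-e_n|^2}{w}-w,\qquad
|D\cdot\nabla\xi|\le\frac Cw\Big(\frac{|\nabla u-e_n|}r+1\Big),
\]
we obtain from \eqref{eq:quad} and the Cauchy--Schwarz inequality
\[
J_r=\int\xi^2w-4\int\xi\,(u-x_n)\,D\cdot\nabla\xi\le Cr^{n-1}+Cr(J_rm_r)^{1/2}+Cr^2m_r .
\]
As $n\ge3$, this gives $J_r\le Cr^2$. Since $(1-\chi_r^2)\zeta$ vanishes near the axis,
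\[
\Big|\int D\cdot\nabla\zeta\Big|=\Big|\int D\cdot\nabla(\chi_r^2\zeta)\Big|\le Cm_r+\frac Cr(J_rm_r)^{1/2}\longrightarrow0 .
\]

Thus $\dv D=0$ away from the $P_i$. The argument for \eqref{eq:axis}, with cutoffs around the points, shows that $\int D\cdot\nabla\zeta=0$ whenever $\zeta\in C_c^\infty(\R^n)$ vanishes at every $P_i$. Hence $-\dv D=\sum a_i(h)\delta_{P_i}$ for a unique $a(h)\in\R^k$.

Conversely, a weak solution of \eqref{eq:bi}, \eqref{eq:pt} minimizes $I_\rho$, so it is some $u_h$. This proves (i) and the last two assertions of (ii).

\medskip
\noindent\textbf{Step 4.} We prove (iii). Since weak solutions are minimizers, $a(h)\in\partial V(h)$. Let $b\in\partial V(h)$ and $g\in H$. For $0<t<1$,
\[
b\cdot(g-h)\le\frac{V(h+t(g-h))-V(h)}t\le\frac{E(u_h+t(u_g-u_h))-E(u_h)}t .
\]
By monotone convergence and \eqref{eq:weak}, as $t\to0$ the right side tends to
\[
\int\D u_h\cdot\nabla(u_g-u_h)=a(h)\cdot(g-h).
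\]
So $b-a(h)$ belongs to the normal cone of $H$ at $h$. Conversely, adding a normal vector to a subgradient gives a subgradient. The normal cone of the polyhedron $H$ is generated by the vectors $\mathbf e_i-\mathbf e_j$ of the light pairs. In view of \eqref{eq:sub}, this proves the equivalence in (iii). Formula \eqref{eq:string} follows from
\[
\int_{[P_i,P_j]}\tau_{ij}\cdot\nabla\zeta\,\ud\mathcal H^1=\zeta(P_i)-\zeta(P_j).
\]

\medskip
\noindent\textbf{Step 5.} We show that $a$ is continuous on $H$. As $\Int H$ is dense in $H$, it is enough to prove that $a(h^l)\to a(h)$ whenever $h^l\in\Int H$ and $h^l\to h\in H$.

By \eqref{eq:bound} we may assume that $a(h^l)\to b$. Lower semicontinuity of $V$ gives $b\in\partial V(h)$, so \eqref{eq:dec} holds. Fix a light pair $(p,q)$ of $h$. We must show that $\sigma_{pq}=0$.

Let $z^l=h-h^l$. For every light pair $(i,j)$ of $h$ we have $z^l_i>z^l_j$, because $h^l\in\Int H$. Choose $t_l\in(z^l_q,z^l_p)$ different from $0$ and from every $z_i^l$. After passing to a subsequence, the sign of $t_l$ and the set $S=\{i:z^l_i>t_l\}$ do not depend on $l$. No light pair $(i,j)$ has $j\in S$ and $i\notin S$. Therefore
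\begin{equation}\label{eq:cut}
\sum_{i\in S}\big(b_i-a_i(h)\big)=\sum_{i\notin S}\big(a_i(h)-b_i\big)=\sum_{i\in S,\ j\notin S}\sigma_{ij}\ge\sigma_{pq}.
\end{equation}

If $t_l>0$, apply \eqref{eq:mass} with $u=u_{h^l}$, $v=u_h$, $t=t_l$ and $\eta$ small. The support of $\varphi$ is compact, since $u$ and $v$ vanish at infinity. We get $\sum_{i\in S}a_i(h^l)\le\sum_{i\in S}a_i(h)$.

If $t_l<0$, apply \eqref{eq:mass} with $u=u_h$, $v=u_{h^l}$ and $t=-t_l$. We get $\sum_{i\notin S}a_i(h)\le\sum_{i\notin S}a_i(h^l)$. In either case, letting $l\to\infty$ in these inequalities and using \eqref{eq:cut} gives $\sigma_{pq}=0$.

To finish (ii), let $\hat h(b)=(u_\rho(P_1),\dots,u_\rho(P_k))$. By \eqref{eq:stab}, $\hat h:\R^k\to H$ is continuous, and $\hat h\circ a$ is the identity. Hence $a$ is a homeomorphism onto the closed set $\mathcal S=\{b:a(\hat h(b))=b\}$. By (iii), $a(\Int H)=\hat h^{-1}(\Int H)$, which is open. If $h$ has a light pair $(i,j)$, then (iii) shows that $a(h)+t(\mathbf e_i-\mathbf e_j)\notin\mathcal S$ for all $t>0$. So $a(h)\notin\Int\mathcal S$.
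\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If there is a weak solution, then $b=a(h)$ for some $h\in H$. By continuity of $a$, \eqref{eq:bound} holds for this $b$. If $\max_ih_i\ge0$, then $M(h)-h_i\le d$ for all $i$, and so $\min_ib_i\ge-c_n(k-1)d^{n-1}$. Otherwise $h_i-m(h)\le d$ for all $i$, and so $\max_ib_i\le c_n(k-1)d^{n-1}$. Both conclusions contradict the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dip}]
Let $L=|P_1-P_2|$ and $h(s)=(s/2,-s/2)$ for $0\le s\le L$. By uniqueness, $u_{h(s)}$ is odd under the reflection that exchanges $P_1$ and $P_2$. So $a(h(s))=(\alpha(s),-\alpha(s))$. The function $\alpha$ is continuous and injective, $\alpha(0)=0$, and
\[
s\,\alpha(s)=\int\D u_{h(s)}\cdot\nabla u_{h(s)}>0\quad\mbox{for }s>0.
\]
Thus $\alpha$ is strictly increasing. By scaling, $\alpha(L)=\gamma_nL^{n-1}$, and $\gamma_n\le c_n$ by Theorem \ref{thm:main}. The cases $q\le\alpha(L)$ follow from Theorem \ref{thm:space}(i) and (ii). For $q>\alpha(L)$, \eqref{eq:dec} holds with $h=h(L)$ and $\sigma_{12}=q-\alpha(L)$. So $u_\rho=u_{h(L)}$, and this function solves the equation only with the charges $\pm\alpha(L)$.
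\end{proof}

\begin{rem}
The conflict with \cite{K,K2} can be checked from Step 1 alone, without any regularity theory. For a dipole with $q>c_nL^{n-1}$, symmetry and \eqref{eq:bound} force $u_\rho=u_{h(L)}$. This one function cannot solve \eqref{eq:bi} for two different values of $q$.
\end{rem}

\section{Proof of Theorem \ref{thm:light}}

As in \cite{BS}, we use a radial barrier with its vertex on the light segment. The pointwise comparison of curvatures made there is replaced by a comparison of masses.

Changing the signs of $u$ and $\rho$ if necessary, we need only treat the lower end. Suppose that a light segment cannot be prolonged past its lower end $y\in\om$. Place the origin at an interior point of the segment close to $y$, subtract a constant, and rescale. We may then assume that $|y|=1$, $\bar B_2\subset\om$, $u(0)=0$ and $u(y)=-1$. There is also a point $z\in B_1\setminus\{0\}$ on the segment with $u(z)=|z|$.

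We have $u\ge-|x|$ in $\bar B_2$. If equality holds at $x$, then
\[
|z|+|x|=u(z)-u(x)\le|z-x|,
\]
so $x$ lies on the ray from $0$ through $y$. Since the segment cannot be prolonged,
\begin{equation}\label{eq:contact}
\{x\in\bar B_2:u(x)=-|x|\}=[0,y].
\end{equation}

Let $g(r)=3^nr^{1-n}-r$, which is positive and decreasing on $(0,2]$. For small $\delta>0$, define
\[
v(x)=-\int_0^{|x|}\frac{g(r)}{\sqrt{g(r)^2+\delta^2}}\,\ud r .
\]
Then $\D v=-\delta^{-1}g(|x|)\,x/|x|$, and
\[
-\dv\D v=-n/\delta\quad\mbox{in }B_2\setminus\{0\}.
\]
With constants $c,C>0$ depending only on $n$,
\begin{equation}\label{eq:gap}
v+|x|\le C\delta^2\quad\mbox{in }\bar B_2,\qquad v+|x|\ge c\delta^2\quad\mbox{for }\tfrac14\le|x|\le2 .
\end{equation}

Let $U_\delta=\{x\in B_2:v>u\}$. By \eqref{eq:gap}, $U_\delta\subset\{u+|x|\le C\delta^2\}$. By \eqref{eq:contact}, $U_\delta$ is therefore relatively compact in $B_2$ for small $\delta$, and $|U_\delta|\to0$ as $\delta\to0$.

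On the other hand, let $x=sy+x'$ with $\frac14\le s\le\frac34$, $x'\perp y$ and $|x'|\le1$. Then
\[
u(x)+|x|\le|x-y|+|x|-1\le4|x'|^2 .
\]
By \eqref{eq:gap}, $U_\delta$ contains a cylinder of length $1/2$ and radius comparable to $\delta$. Hence
\begin{equation}\label{eq:vol}
|U_\delta|\ge c\,\delta^{n-1}.
\end{equation}

Apply \eqref{eq:mass} in $B_2$ with $t=\eta$. Since $v(0)=u(0)$, the function $\varphi$ vanishes near the origin. Thus $\int\varphi\,\ud\rho\le-\frac n\delta\int\varphi\,\ud x$. Letting $\eta\to0$ and using H\"older's inequality, we find
\[
\frac n\delta\,|U_\delta|\le\rho^-(U_\delta)\le\|\rho^-\|_{L^{n-1}(U_\delta)}\,|U_\delta|^{\frac{n-2}{n-1}} .
\]
Together with \eqref{eq:vol}, this gives $\|\rho^-\|_{L^{n-1}(U_\delta)}\ge c>0$ for all small $\delta$. That is impossible, because $|U_\delta|\to0$.

For the last assertion, a light segment of $u_\rho$ would extend to an infinite light ray, whereas $u_\rho$ is bounded. This proves Theorem \ref{thm:light}. \qed

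\section{Proof of Theorem \ref{thm:L2}}

We use a classical divergence identity, which also underlies the second order estimates of Cianchi--Maz'ya \cite{CM}. Related weighted estimates for \eqref{eq:bi} appear in \cite{BIMM}.

Assume first that $\rho\in C_c^\infty(\R^n)$. By \cite{H,BIa}, $u=u_\rho$ is a $C^{1,\alpha}_{loc}$ weak solution with $\sup|\nabla u|<1$. It is smooth by Schauder theory, and $D=\D u$ belongs to $L^2(\R^n)$. We claim that
\begin{equation}\label{eq:L2}
\|D\|_2\le C\big(\|\nabla u\|_2+\|u\|_\infty\|\rho\|_2\big)
\end{equation}
with an absolute constant $C$.

Let
\[
Q=\nabla^2F(\nabla u)=\frac{I+D\otimes D}{\sqrt{1-|\nabla u|^2}},\qquad A=Q^{1/2}\,\nabla^2u\,Q^{1/2}.
\]
The Jacobian matrix of $D$ is $\nabla D=Q^{1/2}AQ^{-1/2}$, and $D$ lies in the eigenspace of the largest eigenvalue of $Q$. Hence
\begin{equation}\label{eq:A}
\operatorname{tr}\big((\nabla D)^2\big)=|A|^2,\qquad|(D\cdot\nabla)D|\le|A|\,|D|,
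\end{equation}
where $|A|$ is the Hilbert--Schmidt norm.

Let $\chi$ be a cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$, with $|\nabla\chi|\le C/R$. Multiply the identity
\[
\dv\big((D\cdot\nabla)D-(\dv D)D\big)=|A|^2-\rho^2
\]
by $\chi^2$ and integrate. By \eqref{eq:A},
\begin{align*}
\int\chi^2(|A|^2-\rho^2)&\le2\int\chi|\nabla\chi||D|(|A|+|\rho|)\\
&\le\frac12\int\chi^2(|A|^2+\rho^2)+4\int|\nabla\chi|^2|D|^2 .
\end{align*}
Letting $R\to\infty$ gives $\|A\|_2\le\sqrt3\,\|\rho\|_2$.

Next, test the equation with $\chi u|D|$. We have $D\cdot\nabla u=|D||\nabla u|$, and $\big|D\cdot\nabla|D|\big|\le|A||D|$ a.e.\ by \eqref{eq:A}. Letting $R\to\infty$, we obtain
\[
\int|D|^2|\nabla u|\le\|u\|_\infty\int|D|\big(|\rho|+|A|\big)\le3\|u\|_\infty\|\rho\|_2\|D\|_2 .
\]
Considering the cases $|\nabla u|\le\frac12$ and $|\nabla u|>\frac12$ separately, we see that
\[
|D|^2\le\tfrac43|\nabla u|^2+2|D|^2|\nabla u|.
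\]
The last two inequalities give \eqref{eq:L2}.

For general $\rho\in L^1\cap L^2$, choose $\rho_l\in C_c^\infty(\R^n)$ converging to $\rho$ in both $L^1$ and $L^2$. By \eqref{eq:stab}, $u_{\rho_l}\to u_\rho$ uniformly and $\nabla u_{\rho_l}\to\nabla u_\rho$ in $L^2$, hence a.e.\ along a subsequence. By \eqref{eq:L2}, the fields $\D u_{\rho_l}$ are bounded in $L^2$. Fatou's lemma shows that $|\nabla u_\rho|<1$ a.e.\ and $\D u_\rho\in L^2$. The fields converge to $\D u_\rho$ a.e., and therefore weakly in $L^2$. Passing to the limit in \eqref{eq:weak} proves Theorem \ref{thm:L2}. \qed

\end{document}
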